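# Hamilton–Jacobi–Isaacs equations with singular memory: comparison, existence, and the value of stochastic Volterra games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a comparison principle, and existence and uniqueness of viscosity solutions, for fully nonlinear second-order Hamilton–Jacobi equations associated with stochastic Volterra equations with singular kernels. The Hamiltonian may be degenerate, nonconvex and path-dependent. Sub- and supersolutions need only be semicontinuous. We deduce that zero-sum stochastic Volterra games with controlled diffusion have a value under the Isaacs condition. The same theorems cover the controlled heat equation with multiplicative space-time white noise. For deterministic Caputo systems, we show that Gomoyunov's minimax and viscosity solutions coincide without a Lipschitz condition on the solution.

## 1. Introduction

Consider the controlled equation

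$$X_t=x_0+\int_0^tK_1(t-s)\,b(s,X,a_s,c_s)\,ds+\int_0^tK_2(t-s)\,\sigma(s,X,a_s,c_s)\,dW_s. \tag{1}$$

The model case is $K_1(t)=t^{\alpha-1}$ and $K_2(t)=t^{\beta-1}$, with $0<\alpha\le1$ and $\frac12<\beta\le1$. These lower bounds are exactly the conditions $K_1\in L^1$ and $K_2\in L^2$. For $\sigma=0$, equation (1) is a Caputo fractional system. For $\beta<1$, it is the basic equation of rough volatility. We ask whether its dynamic programming equation is well posed.

**Previous results.**

* *No noise.* Gomoyunov [1] proved existence and uniqueness of minimax solutions and asked for a viscosity theory. In [2, 3] he proved uniqueness of viscosity solutions that satisfy a special Lipschitz condition, which is essential to his proof.
* *Noise and regular kernels.* For $K_1=K_2=1$ there is an extensive theory of path-dependent PDEs, including Isaacs equations [4, 5, 6]. Possamaï and Talbi [7] obtained a viscosity characterization for control problems with Sobolev-regular kernels.
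* *Noise and singular kernels.* Viens and Zhang [8] introduced the state variable used below and proved an Itô formula. Linear-quadratic problems are solved by Riccati equations [9]. Bolli and de Feo [10] constructed mild solutions of the semilinear Bellman equation for completely monotone kernels, linear dynamics and additive noise. Their paper also surveys the field.
* *Stochastic PDEs.* The general viscosity theory in Hilbert spaces [11, Ch. 3], including its recent extension [12], assumes a Hilbert–Schmidt diffusion coefficient. This excludes multiplicative space-time white noise.

**What is new.** To my knowledge, no comparison theorem was known for the fully nonlinear second-order equation with a singular kernel, even for one player. Theorems A and B give comparison and well-posedness. They require no convexity, nondegeneracy, convolution structure or complete monotonicity. Theorem C gives the value of the game and nearly optimal feedback strategies. Theorem D removes the Lipschitz condition from [2], under exactly the hypotheses of [1]. Proposition E shows that smooth test functions alone cannot give uniqueness on the path space.

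The main new tool is the Lyapunov function of Lemma 2. It controls a Hölder norm, and its time derivative absorbs the singular first- and second-order terms, with constants independent of the dimension.

We also use several established ideas. Adding a nonsmooth term of known sign to a test function goes back to Crandall and Lions (see [11, Ch. 3], and [13] for a related device). Reduction to finite dimensions by partial maximization goes back to Lions (see [11]). We use Ishii's version of Perron's method [14], the convergence argument of Barles and Souganidis [15], and time discretization of games as in [16, 17].

## 2. Setting and results

### Kernels

Let $S\subset\mathbb R^m$ be compact and let $\mu$ be a finite Borel measure with support $S$. Put $E=C(S)$, with the supremum norm $\|\cdot\|$. Let $\mathcal L$ be the space of functionals $\ell\omega=\int\varrho\,\omega\,d\mu$ with $\varrho\in C(S)$.

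Let $H$ be a separable Hilbert space. We fix Borel maps $k,q:[0,T]\times S\to H$ with the following properties.

**(K1)** There are $C$ and $\gamma\in(0,1]$ such that, for all $z,z'\in S$ and all intervals $I\subset[0,T]$,

$$\|k(\cdot,z)-k(\cdot,z')\|_{L^1(0,T)}+\|q(\cdot,z)-q(\cdot,z')\|_{L^2(0,T)}\le C|z-z'|^\gamma,$$

$$\|k(\cdot,z)\|_{L^1(I)}+\|q(\cdot,z)\|_{L^2(I)}\le C|I|^\gamma.$$

**(K2)** For each $\ell\in\mathcal L$, the functions $k_\ell=\int\varrho(z)k(\cdot,z)\,\mu(dz)$ and $q_\ell=\int\varrho(z)q(\cdot,z)\,\mu(dz)$ have continuous representatives on $[0,T]$.

The state is the $E$-valued process

$$\Theta_s(z)=\omega(z)+\int_t^s\langle k(r,z),b(r,\Theta_r,a_r,c_r)\rangle\,dr+\int_t^s\langle q(r,z),\sigma(r,\Theta_r,a_r,c_r)\,dW_r\rangle. \tag{2}$$

Here $W$ is a cylindrical Wiener process on a separable Hilbert space $\Xi$. The drift $b$ takes values in $H$. The coefficient $\sigma$ takes values in the bounded operators $\Xi\to H$, and $\|\sigma\|$ always denotes the operator norm.

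**Example 1: Volterra equations.** Take $S=[0,T]\times\{1,\dots,n\}$, with Lebesgue measure on each component, so that $E=C([0,T];\mathbb R^n)$. Let $H=\mathbb R^n$, and let $k(s,(r,i))$ and $q(s,(r,i))$ be the $i$-th rows of $1_{s<r}K_1(r-s)$ and $1_{s<r}K_2(r-s)$. Start (2) at time $0$ from $\omega\equiv x_0$. Then $\Theta_t$ equals $X$ on $[0,t]$, and on $(t,T]$ it is the forward curve of [8].

Condition (K2) holds because each entry of $k_\ell(t)$ or $q_\ell(t)$ is a sum of terms $\int_0^{T-t}\varrho(t+r)K(r)\,dr$ with $K\in L^1$. For the power kernels, direct integration gives (K1) with $\gamma=\min(\alpha,\beta-\frac12)$. Different components may have different orders.

**Example 2: space-time white noise.** Consider, on $[0,1]$ with Neumann boundary conditions,

$$\partial_tX=\partial_x^2X+b_0(X,a,c)+\sigma_0(X,a,c)\dot W.$$

Take $S=[0,T]\times[0,1]$ with Lebesgue measure, $H=\Xi=L^2(0,1)$, and $k(s,(r,x))=q(s,(r,x))=1_{s<r}G_{r-s}(x,\cdot)$, where $G$ is the heat kernel. The standard heat kernel estimates [18, Ch. 3] give (K1) with $\gamma=\frac14$. Also $k_\ell(s)=\int_s^Te^{(r-s)\partial_x^2}\varrho(r,\cdot)\,dr$ is continuous.

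With $\omega(r,\cdot)=e^{r\partial_x^2}X_0$, the mild solution is $X_t=\Theta_t(t,\cdot)$. The operator $\sigma$ is multiplication by $\sigma_0(\omega(t,\cdot),a,c)$. It is Lipschitz in $\omega$ for the operator norm when $\sigma_0$ is Lipschitz.

### The equation

A *cylinder function* has the form $\varphi(t,\omega)=\phi(t,\ell^1\omega,\dots,\ell^J\omega)$, with $\ell^j\in\mathcal L$ and $\phi\in C^{1,2}([0,T)\times\mathbb R^J)$. Set

$$\nabla\varphi=\sum_j\phi_{x_j}k_{\ell^j}(t),\qquad\nabla^2\varphi=\sum_{i,j}\phi_{x_ix_j}\,q_{\ell^i}(t)\otimes q_{\ell^j}(t). \tag{3}$$

These do not depend on the representation, since $k_\ell$ and $q_\ell$ are linear in $\ell$. We study

$$\mathcal F[u]:=\partial_tu+F(t,\omega,\nabla u,\nabla^2u)=0\quad\text{on }[0,T)\times E,\qquad u(T,\cdot)=g. \tag{4}$$

Let $\mathbb S$ be the space of symmetric trace-class operators on $H$, with the trace norm. The Hamiltonian $F:[0,T]\times E\times H\times\mathbb S\to\mathbb R$ is assumed continuous. Put

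$$\mathcal M_R(\xi,X)=R|\xi|+\tfrac12R^2\operatorname{tr}X^+,\qquad\mathcal M_R[\varphi]=\mathcal M_R(\nabla\varphi,\nabla^2\varphi).$$

Thus $\mathcal M_R(\xi,X)$ is the supremum of $\langle b,\xi\rangle+\frac12\operatorname{tr}(\sigma\sigma^*X)$ over $b\in H$ and $\sigma:H\to H$ with $|b|,\|\sigma\|\le R$. In particular, it is sublinear.

Write $(X,Y)\preceq A$ if $\langle Xh,h\rangle-\langle Yh',h'\rangle\le\langle A(h-h'),h-h'\rangle$ for all $h,h'$. Our hypotheses are the analogues of the usual finite-dimensional ones.

**(F1)** $F(t,\omega,0,0)$ has polynomial growth in $\|\omega\|$, and for some $L>0$,

$$F(t,\omega,\xi,X)-F(t,\omega,\xi',X')\le\mathcal M_{L(1+\|\omega\|)}(\xi-\xi',X-X').$$

**(F2)** For each compact $\mathcal K\subset E$ there are $L_{\mathcal K}>0$ and a nondecreasing modulus $\varpi$ such that

$$F(t,\omega,\xi,X)-F(t,\omega',\xi,Y)\le\varpi(\delta)+\mathcal M_{L_{\mathcal K}\delta}(\xi,A)$$

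whenever $\omega,\omega'\in\mathcal K$, $\delta=\|\omega-\omega'\|$, $A\ge0$ and $(X,Y)\preceq A$.

**Definition.** Let $O$ be relatively open in $[0,T)\times E$. An *$R$-barrier on $O$* is a function $\psi:O\to[0,\infty]$ that is continuous in $t$ for each fixed $\omega$, and is the pointwise limit of a nondecreasing sequence of cylinder functions $\psi_n\ge0$ satisfying

$$\partial_t\psi_n+\mathcal M_R[\psi_n]\le0\quad\text{on }O.$$

A *barrier at $(t_0,\omega_0)$* is an $R$-barrier on a neighbourhood of this point, finite at the point, for some $R>L(1+\|\omega_0\|)$.

An upper semicontinuous (usc) function $u:[0,T]\times E\to[-\infty,\infty)$ is a *subsolution* if $\mathcal F[\varphi](t_0,\omega_0)\ge0$ whenever $t_0<T$, $\varphi$ is a cylinder function, $\psi$ is a barrier at $(t_0,\omega_0)$, and $u-\varphi-\psi$ has a finite local maximum there.

A lower semicontinuous (lsc) function $v$ with values in $(-\infty,\infty]$ is a *supersolution* if, in the same way, $\mathcal F[\varphi]\le0$ at finite local minima of $v-\varphi+\psi$. A *solution* is both a subsolution and a supersolution, and is therefore finite and continuous.

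Barriers are lsc. Sums, positive multiples and translates in $\omega$ of $R$-barriers are $R$-barriers. The barrier is omitted from the inequality because (F1) gives $\mathcal F[\varphi+\psi_n]\le\mathcal F[\varphi]$ near the point. Barriers replace the invariant compact sets used in [2], which do not exist in the presence of noise. Classical solutions are solutions in this sense (see Lemma 5).

### Main results

**Theorem A (comparison).** *Assume (F1) and (F2). Let $u$ be a subsolution and $v$ a supersolution, with $u$ and $-v$ bounded above by a polynomial in $\|\omega\|$. If $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.*

**Theorem B (well-posedness).** *Assume (F1) and (F2). For every continuous $g$ of polynomial growth, (4) has exactly one solution of polynomial growth.*

Increasing $L$ shrinks the class of barriers, so the solution does not depend on the choice of $L$.

For the game, let $\mathcal A$ and $\mathcal C$ be Polish spaces, and assume the following.

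**(G)** The maps $b,\sigma,f$ on $[0,T]\times E\times\mathcal A\times\mathcal C$ are Borel ($\sigma$ in the strong sense). They are continuous in $(t,\omega)$, uniformly with respect to $(a,c)$. The maps $b$ and $\sigma$ are $L$-Lipschitz in $\omega$ and bounded in norm by $L(1+\|\omega\|)$. The function $g$ is continuous, and $|f|+|g|$ is bounded by a polynomial in $\|\omega\|$.

Player $a$ minimizes, and player $c$ maximizes,

$$\mathcal J=\mathbb E\Big[g(\Theta_T)+\int_t^Tf(s,\Theta_s,a_s,c_s)\,ds\Big].$$

A *control* is a progressively measurable process on a stochastic basis carrying $W$. A *feedback* on a partition $\pi=\{t_i\}$ of $[0,T]$ plays a Borel function of $\Theta_{t_i}$ on $[t_i,t_{i+1})$. Put

$$F^{a,c}=\langle b,\xi\rangle+\tfrac12\operatorname{tr}(\sigma\sigma^*X)+f,\qquad F^+=\inf_a\sup_cF^{a,c},\qquad F^-=\sup_c\inf_aF^{a,c}.$$

Both $F^\pm$ are continuous and satisfy (F1). They satisfy (F2) because $(X,Y)\preceq A$ and $A\ge0$ imply $\operatorname{tr}(\sigma^*X\sigma)-\operatorname{tr}(\sigma'^*Y\sigma')\le\|\sigma-\sigma'\|^2\operatorname{tr}A$.

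**Theorem C (value of the game).** *Assume (G) and the Isaacs condition $F^+=F^-=:F$. Let $u$ be the solution of (4). Fix $(t,\omega)$ and $\varepsilon>0$. On every sufficiently fine partition containing $t$, there are feedbacks $\mathsf a$ and $\mathsf c$ such that*

$$\mathcal J(\mathsf a,c)\le u(t,\omega)+\varepsilon,\qquad\mathcal J(a,\mathsf c)\ge u(t,\omega)-\varepsilon$$

*for all controls $a,c$ on every stochastic basis.*

Any two feedbacks can be played against each other. Hence $u=\inf_{\mathsf a}\sup_c\mathcal J=\sup_{\mathsf c}\inf_a\mathcal J$. For one player the Isaacs condition is automatic, and $u$ is the usual value function.

Section 8 states and proves Theorem D and Proposition E. Diffusion coefficients that are only Hölder continuous, as in the rough Heston model, are not covered.

## 3. The Lyapunov function

Call $p$ *admissible* if it is an even integer greater than $8m/\gamma$.

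**Lemma 1.** *There is a sequence $\ell_j\in\mathcal L$ with the following properties. Write $k_j=k_{\ell_j}$, $q_j=q_{\ell_j}$ and $[\omega]=\sup_j|\ell_j\omega|$. Then $\|\omega\|\le[\omega]$, the sets $\{[\omega]\le R\}$ are compact in $E$, and for admissible $p$,*

$$\sum_j\big(\|k_j\|_{L^1(I)}+\|q_j\|_{L^2(I)}\big)^p\le C_p|I|^4. \tag{5}$$

*Proof.* For $n\ge0$, choose a $2^{-n}$-net $S_n\subset S$ with at most $C2^{mn}$ points. For $z\in S_n$, let $\nu_{n,z}\in\mathcal L$ be a probability measure supported within distance $2^{-n}$ of $z$. Enumerate the functionals $\nu_{0,z}$ together with

$$2^{\gamma n/4}(\nu_{n,z}-\nu_{n',z'}),\qquad n'\in\{n,n+1\},\quad z\in S_n,\quad z'\in S_{n'},\quad|z-z'|\le3\cdot2^{-n}.$$

There are at most $C2^{2mn}$ functionals at level $n$. By (K1), each satisfies

$$\|k_j\|_{L^1(I)}+\|q_j\|_{L^2(I)}\le C2^{\gamma n/4}\min(2^{-\gamma n},|I|^\gamma)\le C2^{-\gamma n/4}|I|^{\gamma/2}.$$

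Summing gives (5).

For $z\in S$, choose $z_n\in S_n$ within $2^{-n}$ of $z$. Then $\nu_{n,z_n}\omega\to\omega(z)$, and telescoping gives $|\omega(z)-\nu_{n,z_n}\omega|\le C2^{-\gamma n/4}[\omega]$. Consequently $\|\omega\|\le C[\omega]$, and $|\omega(z)-\omega(z')|\le C2^{-\gamma n/4}[\omega]$ when $|z-z'|\le2^{-n}$. The closed sets $\{[\omega]\le R\}$ are therefore compact by Arzelà–Ascoli. Finally, multiply all the functionals by a constant to obtain $\|\omega\|\le[\omega]$. ∎

Write $\Pi_J=(\ell_1,\dots,\ell_J)$. For functions on $[0,T)\times\mathbb R^J$, define $\nabla$ and $\nabla^2$ by (3), using $k_j$ and $q_j$. For $\eta>0$ and $x\in\mathbb R^J$, put

$$N=N_J(x)=(\eta^p+|x|_p^p)^{1/p}.$$

**Lemma 2.** *Let $p$ be admissible, $M>0$ and $\theta\in(0,1]$. There are $\lambda>0$ and continuous functions $e_j\ge0$ on $[0,T]$, with $e_j(T)=0$ and $\sum_j\sup_te_j^p\le\theta^p$, such that the following holds.*

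*For every $J$ and $\eta>0$ there is a continuous function $\Lambda_J$ on $[0,T]\times\mathbb R^J$, convex in $x$ and of class $C^{1,2}$ for $t<T$, with*

$$\partial_t\Lambda_J+\mathcal M_{MN}[\Lambda_J]\le0, \tag{6}$$

$$\Lambda_J(t,x)\ge e^{p\lambda(T-t)}|x|_p^p,\qquad\Lambda_J(t,0)=e^{p\lambda(T-t)}\eta^p\sum_{j\le J}e_j(t)^p. \tag{7}$$

*Moreover, $\Lambda_J(t,\Pi_J\omega)$ increases with $J$ to a limit $\Lambda_\infty(t,\omega)\in[0,\infty]$ that is continuous in $t$ for each $\omega$.*

*Proof.* Let $B$ be a constant, to be chosen below in terms of $p$ and $M$ only. Define

$$a_j(t)=\int_t^Te^{-2\lambda(s-t)}\big(2B|q_j(s)|^2+4^{-j}\big)\,ds,\qquad c_j(t)=B\int_t^Te^{-\lambda(s-t)}|k_j(s)|\,ds,$$

and $e_j=\sqrt{a_j}+c_j$. By (5), the sequence $(\sup_te_j)_j$ has an $\ell^p$ majorant independent of $\lambda$. Each of its terms tends to $0$ as $\lambda\to\infty$. So we can choose $\lambda$ with $\sum_j\sup_te_j^p\le\theta^p$. Set

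$$z_j=\sqrt{x_j^2+a_jN^2},\qquad y_j=z_j+c_jN,\qquad V=\sum_{j\le J}y_j^p,\qquad\Lambda_J=e^{p\lambda(T-t)}V.$$

The functions $N,z_j,y_j,V$ are convex in $x$. They are $C^{1,2}$ for $t<T$, since $a_j>0$ there. We have $|x_j|\le z_j\le y_j\le|x_j|+e_jN$, and $y_j=e_j\eta$ at $x=0$. This gives (7) and $|y|_p\le2N$.

Since $N_J$ increases with $J$, so does $V$. If $\sum_j|\ell_j\omega|^p=\infty$, then $\Lambda_\infty(\cdot,\omega)\equiv\infty$. Otherwise $\Lambda_\infty$ is given by the same formula with $J=\infty$, and the series converges uniformly in $t$.

It remains to prove (6). Let primes denote derivatives in a direction $v\in\mathbb R^J$, and put

$$P=\sum_jy_j^{p-1}|v_j|,\qquad Q=\sum_j\frac{y_j^{p-1}}{z_j}v_j^2\ \ge\ \sum_jy_j^{p-2}v_j^2.$$

Differentiating $N^p$ once and twice gives

$$|N'|\le N^{1-p}P,\qquad N''+(p-1)\frac{(N')^2}{N}\le(p-1)N^{1-p}Q.$$

As $N''\ge0$, we also get $(N')^2\le N^{2-p}Q$. Next, differentiate $z_j^2$ and use $z_j\ge\sqrt{a_j}N$. This gives

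$$|y_j'|\le|v_j|+e_j|N'|,\qquad y_j''\le\frac{v_j^2}{z_j}+e_j\Big(N''+\frac{(N')^2}{N}\Big).$$

By Hölder's inequality, $\sum y_j^{p-1}e_j\le(2N)^{p-1}$ and $\sum y_j^{p-2}e_j^2\le(2N)^{p-2}$. Insert these bounds into

$$V'=p\sum y_j^{p-1}y_j',\qquad V''=p(p-1)\sum y_j^{p-2}(y_j')^2+p\sum y_j^{p-1}y_j''.$$

We obtain $|V'|\le C_*P$ and $0\le V''\le C_*Q$, where $C_*$ depends only on $p$.

In the first bound take $v_j=\langle k_j,h\rangle$ with $|h|=1$. In the second take $v_j=\langle q_j,h\rangle$, and sum over $h$ in an orthonormal basis of $H$. Then

$$|\nabla V|\le C_*\sum y_j^{p-1}|k_j|,\qquad\operatorname{tr}(\nabla^2V)^+\le C_*\sum\frac{y_j^{p-1}}{z_j}|q_j|^2.$$

On the other hand, $\dot a_j\le2\lambda a_j-2B|q_j|^2$, $\dot c_j=\lambda c_j-B|k_j|$ and $a_jN^2/z_j\le z_j$. Therefore

$$\partial_tV\le p\lambda V-pBN\sum y_j^{p-1}|k_j|-pBN^2\sum\frac{y_j^{p-1}}{z_j}|q_j|^2.$$

With $B=C_*(M+M^2)$ we get $\partial_tV+\mathcal M_{MN}[V]\le p\lambda V$, which is (6). ∎

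For a given centre $(t_0,\omega_0)$ with $t_0<T$, write

$$B_r=\{(t,\omega)\in[0,T]\times E:\ |t-t_0|<r,\ \|\omega-\omega_0\|<r\}.$$

**Lemma 3.** *Let $p$ be admissible.*

*(a) For $R>0$ and $r\in(0,1]$, there is an $R$-barrier $\psi_r$ on $[0,T)\times E$, bounded below by a positive multiple of $[\omega-\omega_0]^p$, such that $\chi_r=\psi_r+(t-t_0)^2$ satisfies*

$$\chi_r(t_0,\omega_0)<\inf\{\chi_r(t,\omega):(t,\omega)\notin B_{r/2}\}.$$

*(b) For each $\omega_0$ there is an lsc function $\Gamma=\Gamma_{\omega_0}$ on $[0,T]\times E$ with*

$$\Gamma(t,\omega)\ge[\omega-\omega_0]^p,\qquad\Gamma(t,\omega_0)=\rho(t)(1+\|\omega_0\|)^p.$$

*Here $\rho$ is continuous, independent of $\omega_0$, and $\rho(T)=0$. If $t_1<T$ and $\Gamma(t_1,\omega_1)<\infty$, then both $\Gamma$ and $\Gamma+3^{-p}(1+\|\omega_1\|)^p\,t$ are barriers at $(t_1,\omega_1)$.*

*Proof.* (a) Apply Lemma 2 with $M=R$, $\eta=1$ and $\theta=r/4$. Since $N\ge1$, the function $\Psi(t,\omega)=\Lambda_\infty(t,\omega-\omega_0)$ is an $R$-barrier. Choose $\tau\in(0,r/2]$ with $e^{\lambda\tau}<2$. If $|t-t_0|\le\tau$ and $\|\omega-\omega_0\|\ge r/2$, then by (7),

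$$\Psi(t,\omega)\ge e^{p\lambda(T-t_0)}(e^{-\lambda\tau}r/2)^p>e^{p\lambda(T-t_0)}(r/4)^p\ge\Psi(t_0,\omega_0).$$

Take $\psi_r=\varepsilon\Psi$, with $\varepsilon\Psi(t_0,\omega_0)<\tau^2$.

(b) Apply Lemma 2 with $M=3L$, $\theta=1$ and $\eta=1+\|\omega_0\|$. Evaluate $\Lambda_J$ and $N_J$ at $x=\Pi_J(\omega-\omega_0)$, and put

$$\Gamma_J=(1+T-t)\Lambda_J+(T-t)\eta^p,\qquad\Gamma=\sup_J\Gamma_J.$$

The two displayed properties follow from (7). By (6) and (7),

$$\partial_t\Gamma_J+\mathcal M_{3LN_J}[\Gamma_J]\le-N_J^p. \tag{8}$$

Since $1+\|\omega\|\le\eta+[\omega-\omega_0]\le2\sup_JN_J$, the open sets

$$O_J=\{\omega:\ 1+\|\omega\|<3N_J\}$$

increase to $E$. Choose $J_0$ with $\omega_1\in O_{J_0}$. There is then $R'>1+\|\omega_1\|$ such that $3N_J>R'$ on one neighbourhood of $\omega_1$ for all $J\ge J_0$. By (8), both functions are $LR'$-barriers there. ∎

## 4. Comparison

We first prove a statement that involves no barriers.

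**Proposition 4.** *Let $F$ be continuous and satisfy (F2). Let $u,-v:[0,T]\times E\to[-\infty,\infty)$ have compact superlevel sets at every real level. For every cylinder function $\varphi$ given by some $\phi\in C^{1,2}(\mathbb R\times\mathbb R^J)$, suppose that*

* *$\mathcal F[\varphi]\ge0$ at every finite global maximum of $u-\varphi$ with $t<T$;*
* *$\mathcal F[\varphi]\le0$ at every finite global minimum of $v-\varphi$ with $t<T$.*

*If $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.*

We use the parabolic Crandall–Ishii lemma [14, Theorem 8.3], with time reversed, in the following form. Let $U$ and $-Z$ be bounded and usc, and let $\Lambda\in C^{1,2}$. Suppose $U(t,x)-Z(t,y)-\Lambda(t,x-y)$ has an interior maximum. Suppose also that the time components of the parabolic superjets of $U$ and $-Z$ are bounded below whenever their other components are bounded. Then, for every $\nu>0$, there are $(a,\xi,X)\in\overline{\mathcal P}^{2,+}U$ and $(a',\xi,Y)\in\overline{\mathcal P}^{2,-}Z$ at the maximum point with

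$$a-a'=\partial_t\Lambda,\qquad\xi=D\Lambda,\qquad(X,Y)\preceq D^2\Lambda+2\nu(D^2\Lambda)^2.$$

*Proof of Proposition 4.* Suppose $u>v$ at $(t_0,\omega_0)$. Replace $u$ by $u-\varepsilon(T-t)$, with $\varepsilon>0$ so small that $2d:=(u-v)(t_0,\omega_0)$ remains positive. The inequality for $u$ becomes $\mathcal F[\varphi]\ge\varepsilon$.

*Step 1: parameters.* Choose $c>0$ with $u,-v\le c$. Choose a compact $\mathcal K\subset E$ such that $[0,T]\times\mathcal K$ contains $\{u\ge-c\}$ and $\{v\le c\}$. By compactness and semicontinuity, there is $r>0$ with $\varpi(r)<\varepsilon$ and

$$u(T,\omega)-v(T,\omega')<d\qquad\text{for }\omega,\omega'\in\mathcal K,\ \|\omega-\omega'\|\le r. \tag{9}$$

Fix an admissible $p$, and take $\lambda$ from Lemma 2 with $M=2L_{\mathcal K}$ and $\theta=1$. Choose $\kappa$ with $\kappa(r/2)^p\ge2c$. Then choose $\eta\in(0,r/2]$ with $\kappa e^{p\lambda T}\eta^p\le d$. Finally choose $J$ such that

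$$\|\omega-\omega'\|<\eta+|\Pi_J(\omega-\omega')|_p\qquad\text{on }\mathcal K\times\mathcal K. \tag{10}$$

This is possible because the sets on which (10) holds are open, increase with $J$, and cover $\mathcal K\times\mathcal K$.

*Step 2: projection.* For $x\in\mathbb R^J$, define

$$U(t,x)=\max\Big(-c,\sup_{\Pi_J\omega=x}u(t,\omega)\Big),\qquad Z(t,x)=\min\Big(c,\inf_{\Pi_J\omega=x}v(t,\omega)\Big).$$

For $t<0$ put $U=-c$ and $Z=c$. By compactness of the level sets, $U$ and $-Z$ are usc and equal $-c$ outside a compact set. Where $U>-c$, the supremum is attained in $\mathcal K$, and similarly for $Z$.

Let $\mathbf k_t,\mathbf q_t:\mathbb R^J\to H$ be the linear maps with columns $k_j(t)$ and $q_j(t)$. Suppose $t<T$, $U(t,x)>-c$ and $(a,\xi,X)\in\overline{\mathcal P}^{2,+}U(t,x)$. We claim that some $\omega\in\mathcal K$ with $\Pi_J\omega=x$ satisfies

$$a+F(t,\omega,\mathbf k_t\xi,\mathbf q_tX\mathbf q_t^*)\ge\varepsilon. \tag{11}$$

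A jet in $\mathcal P^{2,+}U(t,x)$ is realized by a function $\phi\in C^{1,2}$ such that $U-\phi$ has a global maximum at $(t,x)$. If $\omega$ attains the supremum defining $U(t,x)$, then $u-\phi(\cdot,\Pi_J\cdot)$ has a global maximum at $(t,\omega)$. This gives (11). The claim passes to the closure of the jets by compactness of $\mathcal K$ and continuity of $F$, $k_j$ and $q_j$. The symmetric statement holds for $Z$, with "$\le0$" in (11).

At points where $U=-c$, the function $U$ is minimal, so every superjet has $a=0$. The same is true of $-Z$. Together with (11), this verifies the hypothesis on time components in the Crandall–Ishii lemma.

*Step 3: doubling.* Extend $\Lambda_J$ to $t<0$ by extending $k_j,q_j$ as constants in its definition. Consider

$$U(t,x)-Z(t,y)-\kappa\Lambda_J(t,x-y).$$

By (7), this is at least $d$ at $(t_0,\Pi_J\omega_0,\Pi_J\omega_0)$. It is nonpositive wherever $U=-c$ or $Z=c$. So it attains its maximum at a point $(\hat t,\hat x,\hat y)$ where $U>-c$ and $Z<c$. In particular $\hat t\ge0$.

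At this point $\kappa|\hat x-\hat y|_p^p\le2c$, so $|\hat x-\hat y|_p\le r/2$. By (10), all $\omega,\omega'\in\mathcal K$ that project to $\hat x,\hat y$ satisfy

$$\|\omega-\omega'\|\le\min\big(r,\ 2N_J(\hat x-\hat y)\big). \tag{12}$$

Hence $\hat t<T$, by (9).

Apply the Crandall–Ishii lemma, and let $\omega,\omega'$ be given by (11) and its counterpart for $Z$. The relation $\preceq$ is preserved by $X\mapsto\mathbf q_tX\mathbf q_t^*$, and $D^2\Lambda_J\ge0$. Subtract the two inequalities and use (F2), (12) and (6):

$$\varepsilon\le\varpi(r)+\kappa\big(\partial_t\Lambda_J+\mathcal M_{2L_{\mathcal K}N_J}[\Lambda_J]\big)(\hat t,\hat x-\hat y)+O(\nu)\le\varpi(r)+O(\nu).$$

Letting $\nu\to0$, with all other parameters fixed, contradicts $\varpi(r)<\varepsilon$. ∎

**Proof of Theorem A.** Take an admissible $p$ larger than the degree of the polynomial bound. Fix $\omega_0$ and $\varepsilon>0$. By Lemmas 1 and 3(b), the functions $u-\varepsilon\Gamma_{\omega_0}$ and $-v-\varepsilon\Gamma_{\omega_0}$ have compact superlevel sets. Also, $\varepsilon\Gamma_{\omega_0}$ is a barrier at every point with $t<T$ where it is finite. Proposition 4 therefore gives

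$$u-\varepsilon\Gamma_{\omega_0}\le v+\varepsilon\Gamma_{\omega_0}.$$

Evaluate at $(t,\omega_0)$, where $\Gamma_{\omega_0}$ is finite, and let $\varepsilon\to0$. ∎

## 5. Tools for existence

### Stochastic integrals

Let $b_s,\sigma_s$ be progressively measurable on $I=[t,t']$, with $|b_s|,\|\sigma_s\|\le Z$ for a random variable $Z\in L^p$, where $p$ is admissible. Put

$$\mathcal I_s(z)=\int_t^s\langle k(r,z),b_r\rangle\,dr+\int_t^s\langle q(r,z),\sigma_r\,dW_r\rangle.$$

The Burkholder–Davis–Gundy (BDG) inequality and (K1) give

$$\mathbb E\sup_s|\mathcal I_s(z)-\mathcal I_s(z')|^p\le C|z-z'|^{\gamma p}\,\mathbb EZ^p.$$

By Kolmogorov's criterion, $\mathcal I$ has a continuous $E$-valued version. By the stochastic Fubini theorem, $\ell\mathcal I_s$ is given by the same formula with $k_\ell,q_\ell$ in place of $k,q$. Applying BDG to each $\ell_j\mathcal I$ and summing with (5) gives

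$$\mathbb E\sup_{s\in I}[\mathcal I_s]^p\le C|I|^4\,\mathbb EZ^p. \tag{13}$$

Let $Y=\omega+\mathcal I$ and let $\varphi$ be a cylinder function. By the finite-dimensional Itô formula,

$$\varphi(s,Y_s)-\int_t^s\Big(\partial_t\varphi+\langle b_r,\nabla\varphi\rangle+\tfrac12\operatorname{tr}(\sigma_r\sigma_r^*\nabla^2\varphi)\Big)(r,Y_r)\,dr \tag{14}$$

is a local martingale.

Now let $\psi$ be an $R$-barrier on $O$. Suppose that $(s,Y_s)\in O$ and $|b_s|,\|\sigma_s\|\le R$ for $t\le s\le\tau$, where $\tau$ is a stopping time. Each $\psi_n(s,Y_s)$, stopped at $\tau$, is a nonnegative local supermartingale. Monotone convergence gives

$$\mathbb E\,\psi(\tau,Y_\tau)\le\psi(t,\omega). \tag{15}$$

**Lemma 5.** *Assume (F1). Let $\varphi_1$ be a cylinder function and $\psi_1$ a barrier at $(t_0,\omega_0)$. If $\mathcal F[\varphi_1](t_0,\omega_0)\ge0$, then $\varphi_1-\psi_1$ satisfies the subsolution condition at this point. If $\mathcal F[\varphi_1](t_0,\omega_0)\le0$, then $\varphi_1+\psi_1$ satisfies the supersolution condition there.*

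*Proof.* Suppose $\varphi_1-\psi_1-\varphi-\psi$ has a local maximum at the point. Put $\zeta=\varphi_1-\varphi$ and $R_0=L(1+\|\omega_0\|)$. Start $Y$ at $(t_0,\omega_0)$, with $\Xi=H$ and constant $b,\sigma$ of norm at most $R_0$. Let $\tau$ be the minimum of $t_0+\Delta$ and the exit time from a small neighbourhood.

By the maximum property and (15), $\mathbb E\zeta(\tau,Y_\tau)\le\zeta(t_0,\omega_0)$. Apply (14), divide by $\Delta$, let $\Delta\to0$, and take the supremum over $b$ and $\sigma$. This gives $\partial_t\zeta+\mathcal M_{R_0}[\zeta]\le0$ at the point. By (F1), $\mathcal F[\varphi]\ge\mathcal F[\varphi_1]\ge0$. The second statement is symmetric. ∎

The proof uses only that $\varphi_1$ satisfies (14) with continuous derivatives. So every classical solution in that sense is a viscosity solution.

### Perturbing a maximum

Suppose $u-\varphi-\psi$ has a local maximum at $(t_0,\omega_0)$, where $\psi$ is a barrier at this point with constant $R$. Call $r\in(0,1]$ *small* if

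* $t_0+r<T$ and $L(1+\|\omega_0\|+2r)<R$;
* $\psi$ is an $R$-barrier on a neighbourhood of $\overline B_r$;
* the maximum holds over $\overline B_r$.

We use the same term for minima.

A barrier may be infinite on a dense set, so approximating functions must be translated before they are tested. For $h\in E$ write

$$\mathcal F^h[\varphi](t,\omega)=\partial_t\varphi(t,\omega)+F\big(t,\omega+h,\nabla\varphi(t,\omega),\nabla^2\varphi(t,\omega)\big).$$

This is continuous in $(t,\omega,h)$.

**Lemma 6.** *In this situation, let $u$ be real-valued and $r$ small. Let $D_n\subset[0,T]$ be closed, and let $u_n$ be usc on $D_n\times E$, with a common polynomial upper bound. Assume:*

*(i) $\limsup_iu_{n_i}(t_i,\omega_i)\le u(t,\omega)$ whenever $n_i\to\infty$, $t_i\in D_{n_i}$ and $(t_i,\omega_i)\to(t,\omega)$;*

*(ii) $u_n(s_n,\omega_0+h_n)\to u(t_0,\omega_0)$ for some $s_n\in D_n$ and $h_n\in E$ with $s_n\to t_0$ and $h_n\to0$.*

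*Put $\Phi=\varphi+\psi+\chi_r$, with $\chi_r$ from Lemma 3(a). For large $n$, the function $u_n(t,\omega+h_n)-\Phi(t,\omega)$ attains its maximum $m_n$ over $\overline B_r\cap(D_n\times E)$ at a point $(t_n,\omega_n)\in B_{r/2}$. The numbers $m_n$ are bounded.*

*Proof.* The function is usc and is bounded above by $C-\varepsilon[\omega-\omega_0]^p$, uniformly in $n$. Its value at $(s_n,\omega_0)$ tends to $(u-\Phi)(t_0,\omega_0)$, because barriers are continuous in $t$. Hence maximizers exist and lie in a fixed compact set, and $m_n$ is bounded.

By (i), every limit point $(t,\omega)$ of the maximizers satisfies $(u-\Phi)(t,\omega)\ge(u-\Phi)(t_0,\omega_0)$. This forces $\chi_r(t,\omega)\le\chi_r(t_0,\omega_0)$. So every limit point lies in the open set $B_{r/2}$. ∎

### The terminal condition

Fix an admissible $p$ and a constant $C_0$ such that $|g|$ and $|F(\cdot,\cdot,0,0)|$, and in the game also $|f|$, are at most $C_0(1+\|\omega\|)^p$. Call a triple $(\omega_0,d,C)$ *good* if $C\ge3^pC_0$ and

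$$|g(\omega)-g(\omega_0)|\le d+C\|\omega-\omega_0\|^p\qquad\text{for all }\omega.$$

Call a function $w$ on $D\times E$, where $D\subset[0,T]$, *trapped* if $|w-g(\omega_0)|\le d+C\Gamma_{\omega_0}$ for every good triple.

**Lemma 7.** *Trapped functions have a common polynomial bound. For each $\omega_*$, they tend to $g(\omega_*)$ as $(t,\omega)\to(T,\omega_*)$, uniformly over all trapped functions.*

*Proof.* Evaluating at $\omega_0$ gives

$$|w(t,\omega_0)-g(\omega_0)|\le d+C\rho(t)(1+\|\omega_0\|)^p.$$

The triple with $C=3^pC_0$ and $d=C(1+\|\omega_0\|)^p$ is always good. This gives the polynomial bound.

Given $\omega_*$ and $d>0$, continuity and growth of $g$ provide one $C$ such that $(\omega_0,d,C)$ is good for all $\omega_0$ near $\omega_*$. Since $\rho(t)\to0$ as $t\to T$, the limit follows. ∎

## 6. Proof of Theorem B

Uniqueness follows from Theorem A. For existence, let $\mathcal S$ be the set of subsolutions that have a polynomial upper bound and are at most $g$ at time $T$. Put $w=\sup\mathcal S$. Write $w^*$ and $w_*$ for its usc and lsc envelopes.

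*Step 1: $w$ is trapped.* For a good triple, put $w^\pm=g(\omega_0)\pm(d+C\Gamma_{\omega_0})$. Let $w^+$ be finite at $(t_1,\omega_1)$, with $t_1<T$. By Lemma 3(b), $w^+$ is the sum of a barrier at that point and

$$\varphi_1=g(\omega_0)+d-3^{-p}C(1+\|\omega_1\|)^p\,t.$$

Since $\mathcal F[\varphi_1](t_1,\omega_1)\le0$, Lemma 5 shows that $w^+$ is a supersolution. Also $w^+(T,\cdot)\ge g$. In the same way, $w^-\in\mathcal S$. Theorem A now gives $w^-\le w\le w^+$. By Lemma 7, $w$ has polynomial growth and $w^*=w_*=g$ at time $T$.

*Step 2: $w$ is a subsolution.* Suppose $w^*-\varphi-\psi$ has a local maximum at $(t_0,\omega_0)$. Choose $u_n\in\mathcal S$ satisfying (ii) of Lemma 6 with $u=w^*$. Condition (i) holds because $u_n\le w^*$.

For small $r$ and large $n$, we can test $u_n$ at $(t_n,\omega_n+h_n)$ with the translates of $\varphi+(t-t_0)^2$ and $\psi+\psi_r$. This gives

$$\mathcal F^{h_n}[\varphi](t_n,\omega_n)+2(t_n-t_0)\ge0,\qquad(t_n,\omega_n)\in B_r,\quad\|h_n\|\le r.$$

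Letting $r\to0$ yields $\mathcal F[\varphi](t_0,\omega_0)\ge0$. Thus $w^*\in\mathcal S$, and so $w=w^*$.

*Step 3: $w_*$ is a supersolution.* Otherwise $w_*-\varphi+\psi$ has a local minimum, which we may take to be $0$, at a point $(t_0,\omega_0)$ where $\mathcal F[\varphi]>0$. Choose a small $r$ such that $\mathcal F^h[\varphi]-2(t-t_0)>0$ on $\overline B_r$ for $\|h\|\le r$. Choose $d$ strictly between $\chi_r(t_0,\omega_0)$ and the infimum of $\chi_r$ outside $B_{r/2}$. The usc function

$$\zeta=\varphi-\psi-\chi_r+d$$

exceeds $w_*$ at $(t_0,\omega_0)$, and is less than $w_*$ on $\overline B_r\setminus B_{r/2}$.

Take $s_n\to t_0$ and $h_n\to0$ with $w(s_n,\omega_0+h_n)\to w_*(t_0,\omega_0)$. For large $n$,

$$\zeta(t,\omega)<w(t,\omega+h_n)\qquad\text{on }\overline B_r\setminus B_{r/2}.$$

Indeed, at points violating this inequality $\zeta$ is bounded below, so such points lie in a compact set. A limit of such points would satisfy $\zeta\ge w_*$, which is impossible.

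Define $\widetilde w(t,\omega)=\max\{w(t,\omega),\zeta(t,\omega-h_n)\}$ on $B_r+(0,h_n)$, and $\widetilde w=w$ elsewhere. By Lemma 5 and Step 2, $\widetilde w\in\mathcal S$ for large $n$. Hence $\zeta(s_n,\omega_0)\le w(s_n,\omega_0+h_n)$. Since $\zeta$ is continuous in $t$, we get $\zeta(t_0,\omega_0)\le w_*(t_0,\omega_0)$, a contradiction.

Finally, Theorem A gives $w\le w_*$. So $w$ is a solution. ∎

## 7. Proof of Theorem C

By (13) and the contraction principle on short intervals, (2) has a unique solution for all controls and every initial value $\zeta\in L^p$ measurable at time $t$. For admissible $p$, uniformly in the controls and the basis,

$$\mathbb E\sup_{t\le s\le t'}[\Theta_s^\zeta-\zeta]^p\le C(t'-t)^4\,\mathbb E(1+\|\zeta\|)^p,\qquad\mathbb E\sup_s\|\Theta^\zeta_s-\Theta^{\zeta'}_s\|^p\le C\,\mathbb E\|\zeta-\zeta'\|^p. \tag{16}$$

For a partition $\pi=\{t_i\}$, define $w_\pi(T,\cdot)=g$ and

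$$w_\pi(t_i,\omega)=\inf_{a\in\mathcal A}\ \sup_{c(\cdot)}\ \mathbb E\Big[w_\pi(t_{i+1},\Theta_{t_{i+1}})+\int_{t_i}^{t_{i+1}}f\,ds\Big]. \tag{17}$$

Here $\Theta_{t_i}=\omega$, the action $a$ is constant, and the supremum runs over all controls on all stochastic bases.

*Step 1: continuity.* Suppose $w_\pi(t_{i+1},\cdot)$ is continuous with polynomial growth. Fix $\omega$ and $\varepsilon'>0$. We claim that there is $\delta>0$ such that the expectation in (17) changes by at most $\varepsilon'$ when $\omega$ is replaced by a random initial value within distance $\delta$ of $\omega$. The same $\delta$ works for all controls and bases.

Indeed, by (16), with probability arbitrarily close to one, the path of $\Theta^\omega$ lies in a compact set that does not depend on the controls. An equicontinuous family of functions changes uniformly little when a point of a compact set is moved by a small amount. The second estimate in (16), together with uniform integrability, proves the claim.

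By backward induction, every $w_\pi(t_i,\cdot)$ is continuous with polynomial growth.

*Step 2: feedbacks.* For each $\omega$, choose an action that is $\varepsilon'$-optimal in (17). Choose also a ball centred at $\omega$ on which Step 1 applies and on which $w_\pi(t_i,\cdot)$ varies by at most $\varepsilon'$. Countably many of these balls cover $E$. Make them disjoint, and on each resulting cell play the action chosen for its centre. This defines a feedback $\mathsf a$.

Play $\mathsf a$ against any control $c$. Condition on the event that $\Theta_{t_i}$ lies in a given cell, assuming it has positive probability. Under the conditional measure, the increments of $W$ after $t_i$ still form a Wiener process, so we have another stochastic basis. Apply Step 1 and (17) on this basis, and sum over the cells:

$$\mathbb E\Big[w_\pi(t_{i+1},\Theta_{t_{i+1}})+\int_{t_i}^{t_{i+1}}f\,ds\Big]\le\mathbb E\,w_\pi(t_i,\Theta_{t_i})+3\varepsilon'.$$

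Sum over $i$, with $\varepsilon'$ small enough. For $t\in\pi$ we obtain

$$\mathcal J(\mathsf a,c)\le w_\pi(t,\omega)+\varepsilon/2\qquad\text{for all }c. \tag{18}$$

*Step 3: $w_\pi$ is trapped.* Take a good triple, and let $\Gamma_J$ and $O_J$ be as in the proof of Lemma 3(b). Start $\Theta$ at $(t_i,\omega)$, with arbitrary controls. Let $\tau_J$ be the minimum of $t_{i+1}$ and the first time at which $\Theta\notin O_J$.

Before $\tau_J$ we have $|b|,\|\sigma\|\le3LN_J$ and $|f|\le CN_J^p$. By (8) and (14), the process $C\Gamma_J(s,\Theta_s)+\int_{t_i}^s|f|\,dr$, stopped at $\tau_J$, is a nonnegative supermartingale. Each path of $\Theta$ is compact, so $\tau_J=t_{i+1}$ for all large $J$, almost surely. Fatou's lemma gives

$$\mathbb E\Big[C\Gamma(t_{i+1},\Theta_{t_{i+1}})+\int_{t_i}^{t_{i+1}}|f|\,ds\Big]\le C\Gamma(t_i,\omega).$$

Backward induction in (17) now shows that $w_\pi$ is trapped.

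Let $\overline w(t,\omega)$ be the upper limit of $w_\pi(s,\omega')$ as the mesh of $\pi$ tends to $0$ and $(s,\omega')\to(t,\omega)$ with $s\in\pi$. This function is usc. By Lemma 7, it has polynomial growth and equals $g$ at time $T$.

*Step 4: $\overline w$ is a subsolution for $F^+$.* Suppose $\overline w-\varphi-\psi$ has a local maximum at $(t_0,\omega_0)$, and that $\partial_t\varphi+F^+(\cdot,\cdot,\nabla\varphi,\nabla^2\varphi)<0$ there. By (G), there are $a\in\mathcal A$, $\delta>0$ and a small $r$ such that

$$\partial_t\varphi+2(t-t_0)+F^{a,c}(t,\omega+h,\nabla\varphi,\nabla^2\varphi)\le-\delta \tag{19}$$

on $\overline B_r$, for all $c\in\mathcal C$ and $\|h\|\le r$.

Choose partitions $\pi_n$, with mesh tending to $0$, such that $u_n=w_{\pi_n}$ satisfies the hypotheses of Lemma 6 with $u=\overline w$. Take $\Phi$, $m_n$ and $(t_n,\omega_n)\in B_{r/2}$ from that lemma. Let $t'=t_n+\Delta$ be the next point of $\pi_n$. For large $n$ we have $t'<t_0+r$ and $\|h_n\|\le r$.

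Start $\Theta$ at $(t_n,\omega_n+h_n)$, with action $a$ and any control $c$. Put $Y=\Theta-h_n$ and

$$\tau=t'\wedge\inf\{s\ge t_n:\ \|Y_s-\omega_0\|\ge r\}.$$

By (16), $\mathbb P(\tau<t')\le C\Delta^4$. On $\{\tau=t'\}$ we have $u_n(t',\Theta_{t'})\le m_n+\Phi(\tau,Y_\tau)$. On $\{\tau<t'\}$, the quantity $m_n+\Phi(\tau,Y_\tau)$ is bounded below by a constant. The second moments of $u_n(t',\Theta_{t'})$ and $\int|f|\,ds$ are uniformly bounded. The Cauchy–Schwarz inequality therefore gives

$$\mathbb E\Big[u_n(t',\Theta_{t'})+\int_{t_n}^{t'}f\,ds\Big]\le m_n+\mathbb E\Big[\Phi(\tau,Y_\tau)+\int_{t_n}^\tau f\,ds\Big]+C\Delta^2.$$

Apply (14) and (19) to $\varphi+(t-t_0)^2$, and apply (15) to $\psi+\psi_r$. The right-hand side is at most

$$m_n+\Phi(t_n,\omega_n)-\delta\Delta(1-C\Delta^4)+C\Delta^2.$$

The constants do not depend on $n$, $c$ or the basis. Since $m_n+\Phi(t_n,\omega_n)=u_n(t_n,\omega_n+h_n)$, this contradicts (17) for large $n$.

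*Step 5: conclusion.* Theorem A gives $\overline w\le u$. Hence $w_\pi(t,\omega)\le u(t,\omega)+\varepsilon/2$ for all sufficiently fine partitions containing $t$. With (18), this proves the inequality for $\mathsf a$.

Now exchange the players and change the signs of $f$ and $g$. The upper Hamiltonian of the new game is $-F^-(t,\omega,-\xi,-X)$. Because $F^-=F$, the corresponding solution is $-u$. The same argument then gives $\mathsf c$. ∎

## 8. The first-order fractional equation

### Minimax and viscosity solutions coincide

Fix $\alpha\in(0,1)$. Let $AC^\alpha$ be the set of paths $x=x(0)+I^\alpha y$ with $y\in L^\infty(0,T;\mathbb R^n)$, with the supremum norm. Here $I^\alpha$ is the Riemann–Liouville integral, and $y={}^CD^\alpha x$ is the Caputo derivative. The equation studied in [1, 2] is

$$\partial_t^\alpha u(t,x)+\mathsf H\big(t,x(t),\nabla^\alpha u(t,x)\big)=0. \tag{20}$$

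The unknown is non-anticipative: $u(t,x)$ depends only on $x|_{[0,t]}$. The coinvariant derivatives are defined by requiring, for every $x'\in AC^\alpha$ that agrees with $x$ on $[0,t]$,

$$u(\tau,x')-u(t,x)=\partial_t^\alpha u(t,x)(\tau-t)+\int_t^\tau\langle\nabla^\alpha u(t,x),{}^CD^\alpha x'(s)\rangle\,ds+o(\tau-t)\quad\text{as }\tau\downarrow t.$$

A functional is *ci-smooth* if it and these derivatives are continuous.

As in [1], assume that $\mathsf H$ is continuous, that

$$|\mathsf H(t,z,\xi)-\mathsf H(t,z,\xi')|\le c_{\mathsf H}(1+|z|)|\xi-\xi'|,$$

and that for every $R$ there is $\lambda_R$ with

$$|\mathsf H(t,z,\xi)-\mathsf H(t,z',\xi)|\le\lambda_R(1+|\xi|)|z-z'|\qquad\text{for }|z|,|z'|\le R.$$

The sets

$$\mathcal X_i=\{x\in AC^\alpha:\ |x(0)|\le i,\ \ |{}^CD^\alpha x|\le i\,c_{\mathsf H}(1+|x|)\text{ a.e.}\},\qquad i\in\mathbb N,$$

are compact and cover $AC^\alpha$ [2, §4].

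In this subsection we use the viscosity inequalities of [2]. A subsolution $u$ satisfies $\partial_t^\alpha\varphi+\mathsf H(t,x(t),\nabla^\alpha\varphi)\ge0$ whenever $\varphi$ is ci-smooth and $u-\varphi$ attains its maximum over some $[0,T]\times\mathcal X_i$ at a point $(t,x)$ with $t<T$. Supersolutions are defined symmetrically. We do **not** impose the Lipschitz condition (L) of [2].

**Theorem D.** *Let $u$ be a usc subsolution and $v$ an lsc supersolution of (20), both real-valued and non-anticipative. If $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$. Consequently, for every continuous terminal functional on $AC^\alpha$, the minimax solution of [1] is the only continuous non-anticipative viscosity solution.*

*Proof.* Use Example 1 with $K_1(t)=t^{\alpha-1}/\Gamma(\alpha)$, where $\Gamma$ now denotes Euler's function, and $K_2=0$. The Hamiltonian $F(t,\omega,\xi,X)=\mathsf H(t,\omega(t),\xi)$ is continuous and satisfies (F2).

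Let $x^t$ be the path that equals $x$ on $[0,t]$ and has zero Caputo derivative afterwards. The map $(t,x)\mapsto x^t$ is continuous [2, §3.3], and it preserves each $\mathcal X_i$. If $x'=x$ on $[0,t]$, then

$$\ell\big((x')^\tau\big)-\ell(x^t)=\int_t^\tau\langle k_\ell(s),{}^CD^\alpha x'(s)\rangle\,ds.$$

So, for a cylinder function $\varphi$ as in Proposition 4, the functional $\varphi(t,x^t)$ is ci-smooth. Its derivatives are $\partial_t\varphi(t,x^t)$ and $\nabla\varphi(t,x^t)$.

Restrict $u$ and $v$ to the compact set $\{(t,x^t):t\in[0,T],\ x\in\mathcal X_i\}$. Extend them to $[0,T]\times E$ by $-\infty$ and $+\infty$ respectively. By non-anticipativity, these extensions satisfy the hypotheses of Proposition 4. Hence $u\le v$ on $[0,T]\times\mathcal X_i$ for every $i$.

A continuous minimax solution exists by [1, §6]. The minimax inequalities imply the viscosity inequalities, as shown in the proof of the existence theorem in [2, §4]. The last assertion follows. ∎

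### Smooth test functions alone do not suffice

Take $E=C([0,T])$, $H=\mathbb R$ and $k(t,z)=1_{t<z}(z-t)^{\alpha-1}$, with $0<\alpha<1$. Call $\varphi$ *smooth* if it satisfies the chain rule (14) for $\sigma=0$ and constant $b$, with continuous derivatives $\partial_t\varphi$ and $\nabla\varphi$. It need not be a cylinder function.

**Proposition E.** *There is a continuous function $u\not\equiv0$, Lipschitz in $\omega$ and with $u(T,\cdot)=0$, such that for every smooth $\varphi$ the difference $u-\varphi$ has no local extremum in $[0,T)\times E$.*

Thus, if only smooth tests were used, both $u$ and $-u$ would solve (4) with $g=0$, for every $F$.

*Proof.* Let $(I_j)_{j\ge1}$ enumerate the nondegenerate closed subintervals of $[0,T]$ with endpoints in $T\mathbb Q$. Put

$$u(t,\omega)=(T-t)\sum_j2^{-j}\Big(\max_{I_j}\omega+\min_{I_j}\omega\Big).$$

Fix $(t_0,\omega_0)$ with $t_0<T$. Take $\delta>0$ so small that the derivatives of $\varphi$ are bounded on $\overline B_\delta$. Choose $I_j$ that contains $[t_0,t_0+\varepsilon]$ for small $\varepsilon$ and on which $\omega_0$ oscillates by at most $\delta/2$.

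Apply the drift $b=\alpha\delta\varepsilon^{-\alpha}$ on $[t_0,t_0+\varepsilon]$. Then

$$Y_s(z)-\omega_0(z)=\delta\varepsilon^{-\alpha}\big((z-t_0)_+^\alpha-(z-s)_+^\alpha\big)\in[0,\delta],$$

with value $\delta$ at $s=z=t_0+\varepsilon$. By the chain rule, $\varphi$ changes by $O(\varepsilon^{1-\alpha})$ along this path. No term in the series defining $u$ decreases, and $\max_{I_j}$ increases by at least $\delta/2$. Hence $u-\varphi$ increases by at least

$$(T-t_0)2^{-j-1}\delta-O(\varepsilon^{1-\alpha}),$$

which is positive for small $\varepsilon$. Since $\delta$ can be arbitrarily small, $(t_0,\omega_0)$ is not a local maximum. The drift $-b$ shows in the same way that it is not a local minimum. ∎
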